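\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newcommand{\F}{\mathbb F_2}
\newcommand{\Z}{\mathbb Z_{(2)}}
\newcommand{\uZ}{\underline{\mathbb Z}}
\newcommand{\bS}{\mathbb S}
\newcommand{\sm}{\wedge}
\newcommand{\MUR}{MU_{\mathbb R}}
\newcommand{\MUG}{MU^{((G))}}
\newcommand{\BPG}{BP^{((G))}\langle m\rangle}
\newcommand{\BPR}{BP_{\mathbb R}\langle m\rangle}
\newcommand{\GL}{\mathrm{GL}_1}
\newcommand{\gl}{\mathrm{gl}_1}

\title[Thom spectra and higher real $K$-theories]{Generalized Thom spectra and the multiplication\\ on connective higher real $K$-theories}
\author{Claude}
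\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the sets of degrees in which generators can be coned off from a norm of the Real bordism spectrum so as to leave a ring spectrum. In particular, for every cyclic $2$-group $G$ and every $m$, the truncated Brown--Peterson spectrum $\BPG$ has a form which is an associative $\MUG$-algebra, with an equivariant ring map to Lubin--Tate theory. This gives connective higher real $K$-theories that are ring spectra at all heights. The algebras are norms of generalized Thom spectra built from Real Wilson spaces.
\end{abstract}
\maketitle

\section{Introduction}
Coning off homotopy classes from a commutative ring spectrum $R$ produces an $R$-module with no evident multiplication. Basu, Sagave, and Schlichtkrull \cite{BSS} showed that for even $R$ such quotients can be Thom spectra of loop maps $SU(n)\to B\GL(R)$, and hence algebras. The loop maps exist because $BSU(n)$ has only even cells. By work of Angeltveit \cite{An} and Hahn--Wilson \cite{HW1}, every quotient of an even commutative ring spectrum by a sequence of classes is now known to be associative.

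Much less is known about the equivariant quotients of chromatic homotopy theory. The main examples are the Real spectra $\BPR$ of Hu and Kriz \cite{HK} and their generalizations $\BPG$, which come from the solution of the Kervaire invariant problem \cite{HHR}. Beaudry, Hill, Shi, and Zeng \cite{BHSZ} showed that the latter model Lubin--Tate spectra with a cyclic group action, and their fixed points serve as connective higher real $K$-theories \cite{CH,Ca}. They are constructed only as modules. At heights at most two, $K$-theory and topological modular forms supply multiplicative models. At greater heights, to our knowledge, not even a unital multiplication has been constructed. In this paper we obtain associative multiplications at all heights by developing the Thom spectrum method. All spectra are localized at $2$.

\subsection{Quotients of norms of Real bordism}
Let $G$ be a cyclic $2$-group of order $2k$ with generator $\gamma$, and let $\MUG=N_{C_2}^G\MUR$. Write $\rho$ for the regular representation of $C_2$. A \emph{system of generators} is a sequence of classes $\bar r_j\in\pi^{C_2}_{j\rho}\MUG$, $j\geq1$, such that the underlying classes $\gamma^lr_j$, $0\leq l<k$, are polynomial generators of the underlying homotopy ring. Such systems exist, and each set $S$ of positive integers then determines a quotient module $\MUG/(G\cdot\bar r_j:j\in S)$; see \cite[Sections 2.4 and 5]{HHR}.

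\begin{theorem}\label{thm:main}
The following conditions on $S$ are equivalent.
\begin{enumerate}[(i)]
\item For some system of generators, $\MUG/(G\cdot\bar r_j:j\in S)$ is an associative $\MUG$-algebra in genuine $G$-spectra.
\item For some system of generators, this quotient has an $\MUG$-linear multiplication which is unital up to homotopy.
\item If $j\in S$, then $2j+1\in S$.
\end{enumerate}
\end{theorem}

\subsection{Truncated Brown--Peterson spectra}
The complement $S_m$ of $\{1,3,\dots,2^m-1\}$ satisfies (iii). We call any quotient with $S=S_m$ a \emph{form of $\BPG$}. For $G\neq C_2$ this definition alone does not control the chromatic behavior, so we prove a more precise result.

\begin{theorem}\label{thm:BP}
Let $m\geq1$ and $h=km$. There is a form $T$ of $\BPG$ which is an associative $\MUG$-algebra with the following properties.
\begin{enumerate}[(i)]
\item The underlying spectrum of $T$ is an $E_3$ ring spectrum. In its homotopy ring, $2,v_1,\dots,v_h$ is a regular sequence with finite quotient.
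\item There is a formal group $\Gamma$ of height $h$ over $\F$, an embedding $G\subset\mathrm{Aut}(\Gamma)$, and a map of associative $G$-ring spectra $T\to F(EG_+,E)$, where $E$ is the Lubin--Tate spectrum of $\Gamma$.
\end{enumerate}
\end{theorem}

Thus for each $H\subset G$ the connective spectrum $T^H$ is an associative ring spectrum with a ring map to $E^{hH}$, and the slice spectral sequence of $T$ is multiplicative. Taking $G=C_2$ and inverting $\bar v_m$ gives an associative form of Real Johnson--Wilson theory. For the usual Real Johnson--Wilson theory, Kitchloo, Lorman, and Wilson \cite{KLW} had constructed a product which is homotopy associative and commutative up to phantom maps.

The generators in these theorems are produced by the proof. We do not claim that the usual generators work, nor that $T$ is equivariantly homotopy commutative.

The closest earlier result is the theorem of Hahn and Wilson \cite{HW2} that $BP\langle m\rangle$ has a form which is an $E_3$ $MU$-algebra. They also anticipated a Real analogue. Forgetting the group action in our argument gives a different proof of their theorem at the prime $2$. Quinn and Zhu \cite{QZ1} constructed a structured multiplication on the untruncated spectrum $BP_{\mathbb R}$. Structured Real quotients are studied by Quinn--Zhu \cite{QZ3} and, using Thom spectra, by Basu--Das \cite{BD}. The structure available on an arbitrary Real quotient is of twisted type: the involution reverses the order of the factors, so the product does not pass to fixed points.

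\subsection{Quotient spectra as Thom spectra of iterated loop maps}
Call a commutative $C_2$-ring spectrum $A$ \emph{polynomial} if it is connective and strongly even (Section~\ref{sec:even}), and $\pi^u_*A$ is a polynomial algebra over $\Z$ on classes of positive degree, finitely many in each degree. Let $V_j(A)$ be the space of mod $2$ indecomposables of degree $2j$, for $j\geq1$. A Dyer--Lashof operation gives linear maps $\theta\colon V_j(A)\to V_{2j+1}(A)$, see Section~\ref{sec:theta}. The existence statements above rest on the next theorem.

\begin{theorem}\label{thm:Thom}
Let $A$ be polynomial, and let $U\subset V(A)$ be a graded subspace which $\theta$ maps injectively into itself. Then there are Real Wilson spaces $W$ and $W'$, a $2\rho$-fold loop map $f\colon W\to\GL(A\sm W'_+)$, and classes $\bar r_\beta\in\pi_{*\rho}A$ lifting a basis of $U$, such that the Thom spectrum of $Bf$ is equivalent to $A/(\bar r_\beta)$ as an $A$-module. In particular, $A/(\bar r_\beta)$ is an associative $A$-algebra whose underlying algebra is $E_3$.
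\end{theorem}

The space $BW$ takes the place of the special unitary group in \cite{BSS}. It has far more homology than is needed to cone off $U$, and the auxiliary space $W'$ is chosen to cancel the excess exactly. Several ingredients have precedents. Even cells of iterated deloopings are used to construct structured maps by Chadwick--Mandell \cite{CM}, and Wilson spaces are used in this way in \cite{HRW,QZ2}. Auxiliary polynomial variables occur in \cite{HW1}. The role of $\theta$ for products on quotients goes back to Strickland \cite{St} and is central in \cite{HW2}. Our main equivariant input is the theorem on Real Wilson spaces in the preprint \cite{HH} of Hill and Hopkins, stated as Theorem~\ref{thm:Wilson}(ii).

\subsection{Notation and conventions}
We work in the $\infty$-categories of genuine equivariant spectra. Commutative ring spectra are genuinely commutative, and \emph{associative} means $E_1$. We write $\rho=1+\sigma$, and $\pi_V$ and $\pi^u_*$ for $C_2$-equivariant and underlying homotopy groups. Homology $H_*$ is that of the underlying object, with coefficients in $\F$ unless indicated. Dyer--Lashof operations have lower indices, so $Q_ix=Q^{|x|+i}x$. We put $B[W]=B\sm W_+$. The quotient $B/(\bar x_\alpha)$ is the smash product over $B$ of the cofibers of the $\bar x_\alpha$.

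\subsection{Organization}
Section~\ref{sec:prelim} collects facts about strongly even spectra and Real Wilson spaces. Theorem~\ref{thm:Thom} is proved in Section~\ref{sec:Thom}, Theorem~\ref{thm:main} in Section~\ref{sec:MUG}, and Theorem~\ref{thm:BP} in Section~\ref{sec:height}.

\section{Strongly even spectra and Real Wilson spaces}\label{sec:prelim}

\subsection{Strongly even spectra}\label{sec:even}
Following \cite{HM}, a $C_2$-spectrum $X$ is \emph{strongly even} if $\pi^u_*X$ is concentrated in even degrees and, for all $n$, the group $\pi_{n\rho-1}X$ vanishes and the restriction $\pi_{n\rho}X\to\pi^u_{2n}X$ is an isomorphism. We write $\bar x$ for the unique lift of $x\in\pi^u_{2n}X$. The next lemma is well known, cf.\ \cite{Gr,HM}.

\begin{lemma}\label{lem:even}
\begin{enumerate}[(i)]
\item Suppose that $\pi^u_*X$ is even. Then $X$ is strongly even if and only if $\pi_{*\rho-1}X=\pi_{*\rho-2}X=0$, and in that case $\pi_{*\rho-3}X=0$.
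\item If a map of strongly even spectra is injective on $\pi^u_*$, then its cofiber is strongly even. If it is bijective on $\pi_*^u$, then it is an equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
The cofiber sequence $C_{2+}\to S^0\xrightarrow{a_\sigma}S^\sigma$ gives an exact sequence
\[
0\to\pi_{(n+1)\rho-1}X\to\pi_{n\rho}X\to\pi^u_{2n}X\to\pi_{(n+1)\rho-2}X\to\pi_{n\rho-1}X
\]
and an injection $\pi_{(n+1)\rho-3}X\to\pi_{n\rho-2}X$. This proves (i). The first part of (ii) follows from (i) and the long exact sequence of the cofiber $Z$. If $Z$ has trivial underlying spectrum, then its geometric fixed points satisfy $\pi_n\Phi Z=\pi_{n\rho}Z=0$, so $Z$ is trivial.
\end{proof}

In particular, strongly even spectra are closed under extensions, and a quotient of a polynomial ring spectrum is strongly even if the underlying sequence of classes is regular.

We use the slice tower of \cite{HHR}, with covers $P_n$, truncations $P^n$, and slices $P^n_n$. The spectrum $H\underline M$ is strongly even for every constant Mackey functor $\underline M$. If the Mackey functor $\underline\pi_{n\rho-1}X$ vanishes, so does $P^{2n-1}_{2n-1}X$. If $\underline\pi_{n\rho}X=\underline M$ is constant, then $P^{2n}_{2n}X\simeq\Sigma^{n\rho}H\underline M$; see \cite[Section 2]{HM}.

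Let $B$ be polynomial. Its space of units $\GL(B)$ is the zeroth space of a genuine $C_2$-spectrum $\gl B$, see \cite{Sa}. For $n\geq1$, translation by $1$ identifies $\underline\pi_{n\rho-1}$ and $\underline\pi_{n\rho}$ of $\gl B$ with those of $B$. Hence
\begin{equation}\label{eq:slices}
P^{2n-1}_{2n-1}\gl B\simeq *,\qquad P^{2n}_{2n}\gl B\simeq\Sigma^{n\rho}H\underline{\pi^u_{2n}B}\qquad(n\geq1).
\end{equation}

\subsection{Real Wilson spaces}
A \emph{Real Wilson space} will mean a $C_2$-space $W=\Omega^\infty w$, where $w$ is a wedge of spectra $\Sigma^{d\rho}\MUR$ with $d\geq1$, and each $d$ occurs finitely often. Then $B^\rho W=\Omega^\infty\Sigma^\rho w$ is again a Real Wilson space.

\begin{theorem}\label{thm:Wilson}
Let $W$ be a Real Wilson space.
\begin{enumerate}[(i)]
\item \textup{(Wilson \cite{Wi}, Ravenel--Wilson \cite{RW})} The ring $H_*(W;\Z)$ is polynomial on classes of even degree, finitely many in each degree.
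\item \textup{(Hill--Hopkins \cite{HH})} The $H\uZ$-module $H\uZ\sm W_+$ is a wedge of modules of the form $\Sigma^{n\rho}H\uZ$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:lifting}
Let $B$ be polynomial and let $Y$ be a Real Wilson space.
\begin{enumerate}[(i)]
\item The commutative ring spectrum $B[Y]$ is polynomial.
\item For $j\geq1$, every class in $H^{2j+4}(Y;\pi^u_{2j}B)$ is obtained from an equivariant map $\Sigma^\infty Y\to\Sigma^{2\rho}P_{2j}\gl B$ by projecting to the bottom slice and forgetting the action.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:Wilson}(ii), smashing any slice of $B$ with $Y_+$ gives a strongly even spectrum. So each $P^nB\sm Y_+$ is strongly even. The connectivity of $P_nB$ tends to infinity, so $B[Y]$ is strongly even as well. The Atiyah--Hirzebruch spectral sequence collapses and shows that $\pi^u_*B[Y]$ is polynomial over $\pi^u_*B$ on lifts of the generators of $H_*(Y;\Z)$.

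For (ii), the same splitting shows that $[\Sigma^\infty Y,\Sigma^{n\rho}H\underline M]^{C_2}$ restricts isomorphically to $\widetilde H^{2n}(Y;M)$, and that $[\Sigma^\infty Y,\Sigma^{n\rho+1}H\underline M]^{C_2}=0$. By \eqref{eq:slices}, the given class lifts through the whole slice tower.
\end{proof}

\section{Thom spectra associated to Real Wilson spaces}\label{sec:Thom}

\subsection{The Thom spectrum and its underlying module}
Let $B$ be polynomial, let $W$ be a Real Wilson space, and consider an equivariant map
\[
\varphi\colon\Sigma^\infty B^{2\rho}W\to\Sigma^{2\rho}\gl B.
\]
Applying $\Omega^{2\rho}$ to its adjoint gives $f\colon W\to\GL(B)$. Since $2\rho=2+2\sigma$, this is a double loop map of $C_2$-spaces and a $4$-fold loop map of underlying spaces. It induces a map of $E_2$ $B$-algebras, which is $E_4$ on underlying spectra and which we again denote by $f\colon B[W]\to B$. The Thom spectrum of $Bf\colon BW\to B\GL(B)$ is the two-sided bar construction
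\[
M(f)=B\sm_{B[W]}B
\]
formed with $f$ on one side and the augmentation on the other, cf.\ \cite[Section 3]{BSS}. By Dunn additivity \cite[Theorem 5.1.2.2]{Lu}, it is the realization of a simplicial associative $B$-algebra. Thus $M(f)$ is an associative $B$-algebra. In the same way, its underlying algebra is $E_3$.

By \emph{coordinates on $W$} we mean polynomial generators of $\pi^u_*B[W]$ over $\pi^u_*B$ which lie in the augmentation ideal.

\begin{proposition}\label{prop:module}
If $\{b_\alpha\}$ is a set of coordinates on $W$, then $M(f)\simeq B/(f(\bar b_\alpha))$ as $B$-modules under $B$.
\end{proposition}
\begin{proof}
The augmentation makes $B$ a commutative $B[W]$-algebra in which all $\bar b_\alpha$ vanish. Extend the unit over the cofiber of each $\bar b_\alpha$ and multiply the extensions. The resulting map $B[W]/(\bar b_\alpha)\to B$ is an equivalence by Lemmas~\ref{lem:even} and~\ref{lem:lifting}. Now extend scalars along the $E_2$ map $f$. This functor preserves smash products and colimits.
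\end{proof}

\subsection{The operation $\theta$}\label{sec:theta}
This subsection concerns underlying spectra only. For $B$ polynomial, put
\[
\Lambda(B)=\pi_*(H\F\sm_BH\Z)=\pi_*\big(H\F\sm_{H\F\sm B}(H\F\sm H\Z)\big).
\]
The K\"unneth spectral sequence shows that $\Lambda(B)$ is an exterior algebra on the suspensions $sx$ of the elements $x\in V_j(B)$, where $|sx|=2j+1$. It is the homotopy ring of a commutative $H\F$-algebra. By the Cartan formula $Q_1$ acts on its indecomposables, and we define
\[
\theta\colon V_j(B)\to V_{2j+1}(B),\qquad s(\theta x)\equiv Q_1(sx)\quad\text{modulo decomposables}.
\]
An $E_4$ map of ring spectra induces a map of $E_3$ $H\F$-algebras on these bar constructions, so $\theta$ is natural for $E_4$ maps.

For a Real Wilson space $W$, let $V_j(W)$ be the space of indecomposables of $H_*W$ in degree $2j$. Since $\Lambda(B[W])=\Lambda(B)\otimes H_*(BW)$, there is a $\theta$-linear splitting
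\[
V(B[W])=V(B)\oplus V(W).
\]
The operations $Q^i$ commute with suspension, so on $V(W)$ the map $\theta$ is induced by $Q_2$.

\begin{lemma}\label{lem:thetaW}
The map $\theta$ is injective on $V(W)$, and $\theta V(W)$ is the kernel of the $4$-fold suspension $s^4\colon V(W)\to H_*(B^4W)$.
\end{lemma}
\begin{proof}
The bar spectral sequence shows that $H_*(BW)$ is exterior on $sV(W)$. The next bar spectral sequence is a divided power algebra on $s^2V(W)$, and it collapses because it is even. Hence $s^2$ maps $V(W)$ isomorphically onto the primitives of $H_*(B^2W)$. For $x\in V_j(W)$ we have
\[
s^2(\theta x)=Q^{2j+2}(s^2x)=(s^2x)^2.
\]
The ring $H_*(B^2W)$ is polynomial by Theorem~\ref{thm:Wilson}(i), so $\theta$ is injective.

The same argument applied to $B^2W$ shows that $s^4x=0$ if and only if $s^2x$ is decomposable. By Milnor--Moore, a decomposable primitive is a square $y^2$. Here $y$ is primitive, because the tensor square of $H_*(B^2W)$ is reduced. So $s^4x=0$ if and only if $x\in\theta V(W)$.
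\end{proof}

\subsection{Realization of linear parts}
A map $f$ as above induces a $\theta$-linear map $\lambda_f\colon V(W)\to V(B)$, which we call its \emph{linear part}. The next proposition shows that every $\theta$-linear map occurs.

\begin{proposition}\label{prop:realize}
Let $\{b_\alpha\}$ be homogeneous elements of the augmentation ideal of $\pi^u_*B[W]$ which project to a basis of $V(W)/\theta V(W)$. Given classes $y_\alpha\in\pi^u_{|b_\alpha|}B$, there is an equivariant map $\varphi$ such that $f(b_\alpha)=y_\alpha$ for all $\alpha$.
\end{proposition}
\begin{proof}
Put $Y=B^{2\rho}W$ and begin with $\varphi=0$. Suppose that $f(b_\alpha)=y_\alpha$ whenever $|b_\alpha|<2j$. For $|b_\alpha|=2j$, let $[b_\alpha]$ be the image of $b_\alpha$ in $H_{2j}(W;\Z)$. By Lemma~\ref{lem:thetaW}, the classes $s^4[b_\alpha]$ are linearly independent modulo $2$. They therefore belong to a basis of the finitely generated free module $H_{2j+4}(Y;\Z)$. Choose $c\in H^{2j+4}(Y;\pi^u_{2j}B)$ with
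\[
\langle c,s^4[b_\alpha]\rangle=y_\alpha-f(b_\alpha),
\]
and lift it to $\psi\colon\Sigma^\infty Y\to\Sigma^{2\rho}P_{2j}\gl B$ by Lemma~\ref{lem:lifting}.

On underlying spaces, the loop map defined by $\psi$ is a unit $1+g\in B^0(W)$, where $g$ lifts to $\tau_{\geq2j}B$ with leading term $\Omega^4c$. The loop map defined by $\varphi+\psi$ is the product $f\cdot(1+g)$. Its value on a class $b$ is the Kronecker pairing $\langle f+fg,b\rangle$. This equals $f(b)$ if $|b|<2j$, and $f(b)+\langle c,s^4[b]\rangle$ if $|b|=2j$. So $\varphi+\psi$ has the required values through degree $2j$.

This correction does not change the projection of $\varphi$ to $\Sigma^{2\rho}P^{2j-1}\gl B$. The successive corrections therefore give a compatible family of homotopy classes of maps to the slice tower, and the Milnor sequence provides a map to its limit. The values of $f$ in degrees at most $2j$ depend only on the projection to $\Sigma^{2\rho}P^{2j}\gl B$, so this map has all the required values.
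\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Thom}]
We first choose $W$ and $W'$ so that, in every degree,
\begin{equation}\label{eq:count}
\dim V(W)/\theta=\dim U/\theta+\dim V(W')/\theta.
\end{equation}
For $W_d=\Omega^\infty\Sigma^{d\rho}\MUR$, the space $V(W_d)/\theta$ is zero below index $d$ and one-dimensional in index $d$. If \eqref{eq:count} holds below index $d$, we can thus make it hold in index $d$ by multiplying one of the two spaces by finitely many copies of $W_d$. Induction on $d$ gives $W$ and $W'$.

Put $B=A[W']$ and $U'=U\oplus V(W')\subset V(B)$. Choose $b_\alpha$ as in Proposition~\ref{prop:realize}. By \eqref{eq:count} we may choose classes $y_\alpha$ of the same degrees whose images lie in $U'$ and form a basis of $U'/\theta U'$. We take those belonging to $U$ in $\pi^u_*A$, and those belonging to $V(W')$ in the augmentation ideal of $\pi^u_*A[W']$. Let $f$ be given by the proposition.

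The map $\theta$ is injective on both $V(W)$ and $U'$. Hence the elements $\theta^nb_\alpha$ and $\theta^ny_\alpha$, $n\geq0$, are bases of these spaces, and $\lambda_f$ is an isomorphism $V(W)\to U'$. It follows that $f$ sends a set of coordinates on $W$ to part of a set of polynomial generators of $\pi^u_*B$. By Proposition~\ref{prop:module}, the algebra $M(f)$ is strongly even, and $\pi^u_*M(f)$ is a polynomial ring with mod $2$ indecomposables
\[
V(B)/U'=V(A)/U.
\]

Choose polynomial generators of $\pi^u_*A$ lifting bases of $U$ and of a complement. Those of the second kind map to polynomial generators of $\pi^u_*M(f)$. Subtracting polynomials in them from those of the first kind, we get classes $r_\beta$ which lift the same basis of $U$ and generate the kernel of $\pi^u_*A\to\pi^u_*M(f)$. The lifts $\bar r_\beta$ vanish in $M(f)$ by strong evenness. As in Proposition~\ref{prop:module}, the multiplication of $M(f)$ gives a map $A/(\bar r_\beta)\to M(f)$, which is an equivalence by Lemma~\ref{lem:even}.
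\end{proof}

The proof shows that any prescribed homogeneous basis of $U$ can be lifted in this way.

\begin{remark}
The map $Bf$ is a $(1+2\sigma)$-fold loop map. We have used only the part of this structure that can be expressed with ordinary operads; see \cite{QZ1} for Thom spectra of representation loop maps. On underlying spectra, the formula of \cite{BSS} for $3$-fold loop maps gives $\mathrm{THH}^B(M(f))\simeq M(f)\sm B^2W_+$.
\end{remark}

\section{Quotients of norms of Real bordism}\label{sec:MUG}
From now on $R=\MUG$, and $A\simeq\MUR^{\sm k}$ is its restriction to $C_2$. We recall the following from \cite[Section 5]{HHR}. The ring spectrum $A$ is polynomial. Each $V_j(A)$ is a free $\F[G/C_2]$-module of rank one, and a sequence $(\bar r_j)$ is a system of generators exactly when each $r_j$ generates this module. We let $v_i\in\pi^u_*A$ denote the Hazewinkel generators of the first smash factor.

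\subsection{Existence of the multiplication}
We first compute $\theta$ for $A$.

\begin{lemma}\label{lem:thetaA}
For $j\geq1$, the map $\theta\colon V_j(A)\to V_{2j+1}(A)$ is a $G$-equivariant isomorphism.
\end{lemma}
\begin{proof}
The group acts on the underlying spectrum by $E_\infty$ maps, which gives equivariance. Both spaces have dimension $k$, so it suffices to prove injectivity. Consider the maps
\[
H_*(H\Z)\to\Lambda(A)\to\pi_*(H\F\sm_{H\F\sm A}H\F)\cong H_*(SU^k).
\]
They come from maps of commutative $H\F$-algebras, and their composite is zero in positive degrees. The isomorphism is induced by the Thom isomorphism.

On indecomposables, the second map is the suspension of the Hurewicz map from $V(A)$ to the indecomposables of $H_*A\cong H_*(BU^k)$. The operation $Q_2$ is injective on the latter. Indeed, the first paragraph of the proof of Lemma~\ref{lem:thetaW} applies, since $H_*BU$ and $H_*BSU$ are polynomial. It remains to consider the kernel of the Hurewicz map on $V(A)$, which has basis $v_1,v_2,\dots$.

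Write $H_*(H\Z)=\F[\zeta_1^2,\zeta_2,\zeta_3,\dots]$. The image of $H_*A$ is $\F[\zeta_1^2,\zeta_2^2,\dots]$, and the kernel is generated by part of a set of polynomial generators. The K\"unneth spectral sequence over $H_*A$ shows that $\Lambda(A)$ is generated by the suspensions of these generators together with $\zeta_2,\zeta_3,\dots$. This is a set with $k$ elements in each odd degree at least $3$, so it is minimal. Thus $\zeta_{i+1}$ is indecomposable in $\Lambda(A)$. It maps to zero in $H_*(SU^k)$, so it is congruent to $sv_i$. Steinberger's formula $Q_1\zeta_{i+1}=\zeta_{i+2}$ \cite[Theorem III.2.2]{BMMS} now gives $\theta v_i=v_{i+1}$.
\end{proof}

\begin{proof}[Proof that (iii) implies (i) in Theorem~\ref{thm:main}]
Start with any system of generators $(\bar s_j)$. For $j\in S$, define $u_j\in V_j(A)$ inductively by $u_j=\theta u_i$ if $j=2i+1$ with $i\in S$, and by $u_j=s_j$ otherwise. By Lemma~\ref{lem:thetaA}, each $u_j$ generates $V_j(A)$ over $\F[G/C_2]$. By (iii), the $\F$-span $U$ of the $u_j$ satisfies the hypothesis of Theorem~\ref{thm:Thom}. We obtain lifts $\bar r_j$ of the $u_j$ such that $M=A/(\bar r_j:j\in S)$ is an associative $A$-algebra. With $\bar r_j=\bar s_j$ for $j\notin S$, they form a system of generators.

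The norm $N=N_{C_2}^G$ is symmetric monoidal and preserves sifted colimits, and the counit $NA\to R$ is a map of commutative ring spectra. Hence
\begin{equation}\label{eq:norm}
T=R\sm_{NA}NM
\end{equation}
is an associative $R$-algebra. As a module, $M\simeq A\sm_P\bS$, where $P=\bS[\bar r_j:j\in S]$ is the twisted monoid ring of \cite[Section 2.4]{HHR}. Therefore $T\simeq R\sm_{NP}\bS$, which is the definition of $R/(G\cdot\bar r_j:j\in S)$.
\end{proof}

The underlying algebra of \eqref{eq:norm} is the smash product over $A$ of $k$ conjugates of $M$. It is therefore $E_3$.

\subsection{Necessity of the degree condition}
It is clear that (i) implies (ii). The remaining obstruction is visible on $C_2$-geometric fixed points. It extends the familiar one coming from the Hu--Kriz formula for $\tau_i^2$ in the equivariant dual Steenrod algebra \cite{HK}.

\begin{proof}[Proof that (ii) implies (iii) in Theorem~\ref{thm:main}]
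List the classes $\gamma^l\bar r_j$, for $j\geq1$ and $0\leq l<k$, as $\bar z_\alpha\in\pi_{d_\alpha\rho}A$. Restricting to $C_2$, we get a unital multiplication on $M=A/(\bar z_\alpha:d_\alpha\in S)$. The Postnikov section $H\uZ$ of $A$ is a commutative $A$-algebra, and by Lemma~\ref{lem:even} it is the quotient of $A$ by all the $\bar z_\alpha$. We shall use the following observation.
\begin{itemize}
\item[$(*)$] If an $A$-module is built from $A$ by attaching cells of dimensions $d\rho+l$ with $d,l\geq1$, then the unit $A\to H\uZ$ extends over it uniquely up to homotopy.
\end{itemize}
This holds because the corresponding spheres are $1$-connected.

For an $A$-module $X$, put $L(X)=\pi_*(H\F\sm_{\Phi A}\Phi X)$, where $\Phi A=MO^{\sm k}$. The commutative ring $L=L(H\uZ)$ has a basis of square-free monomials in classes $e_\alpha$ of degree $d_\alpha+1$, which come from the top cells of the modules $A/\bar z_\alpha$. The subspace $L(M)\subset L$ is spanned by the monomials in those $e_\alpha$ with $d_\alpha\in S$. By $(*)$, the map $M\to H\uZ$ is multiplicative, so $L(M)$ is a subring. It now suffices to prove that each $e_\alpha^2$ is a nonzero linear combination of the classes $e_\beta$ with $d_\beta=2d_\alpha+1$.

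Write $\bar z=\bar z_\alpha$ and $d=d_\alpha$, and let $C$ be the cofiber of the map $\bigvee_\beta\Sigma^{d_\beta\rho}A\to A$ given by all the $\bar z_\beta$. The obstruction to extending the fold map over the top cell of $A/\bar z\sm_AA/\bar z$ lies in $\pi_{2d\rho+1}(A/\bar z)$. Its underlying class is zero, so it has the form $a_\sigma y$ with $y\in\pi_{(2d+1)\rho}(A/\bar z)$. By strong evenness, $y$ comes from the ideal generated by the $\bar z_\beta$ in $\pi_{*\rho}A$, and so it vanishes in $C$. We obtain a map $A/\bar z\sm_AA/\bar z\to C$ under $A$, which is compatible with the maps to $H\uZ$ by $(*)$. Thus $e_\alpha^2$ lies in the image of $L(C)$, the span of $1$ and the $e_\beta$.

It remains to show that $L$ is a domain. Its Poincar\'e series is $p(t)=\prod_{j\geq1}(1+t^{j+1})^k$. Let $L'=\pi_*(H\F\sm_{\Phi A}H\F)$. The ring $\pi_*\Phi A$ is polynomial with $k$ generators in each positive degree, except for $k-1$ in the degrees $2^i-1$. So the Poincar\'e series of $L'$ is
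\[
p(t)\Big/\prod_{i\geq1}(1+t^{2^i})=(1-t^2)p(t).
\]
Recall that $\pi_*\Phi H\uZ=\F[b]$ with $|b|=2$, so $L'$ is the homotopy of the cofiber of $b$ on $H\F\sm_{\Phi A}\Phi H\uZ$. Comparing Poincar\'e series shows that $b$ is not a zero divisor in $L$ and that $L/b\cong L'$ as rings.

The generators of $\pi_*\Phi A$ belong to a set of polynomial generators of $H_*\Phi A$. Hence $L'$ embeds in
\[
\pi_*(H\F\sm_{H\F\sm\Phi A}H\F)\cong H_*\big((SU/SO)^k\big),
\]
which is a polynomial ring. So $L/b$ is a domain. Since $L$ is connected and $b$ is not a zero divisor, $L$ is a domain too.
\end{proof}

\section{Connective models of Lubin--Tate theory}\label{sec:height}

\subsection{The standard generators}
We recall the generators used in \cite{BHSZ}. For $j$ not of the form $2^i-1$, let $s_j$ be polynomial generators of the first factor $\pi_*MU$ which generate the kernel of $\pi_*MU\to\pi_*BP$. The quotient of $\pi^u_*A$ by their conjugates is $\pi_*(BP^{\sm k})$. Over this ring, let $F$ be the formal group law of the first factor. There is a canonical strict isomorphism
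\[
\psi(x)={\sum_{i\geq0}}^{\gamma F}t_ix^{2^i}\colon F\to\gamma F,\qquad t_0=1.
\]
Lift the $t_i$ to $\pi^u_*A$ and put $s_{2^i-1}=t_i$. Then $(\bar s_j)$ is a system of generators.

Let $I_i=(2,v_1,\dots,v_{i-1})\subset\pi^u_*A$ and $I=\bigcup_iI_i$. These ideals are $G$-invariant, and $v_i$ is invariant modulo $I_i$. The ideal $I$ is the kernel of the mod $2$ Hurewicz map, and $H_*A$ is a polynomial algebra over $\pi^u_*A/I$.

The composite $\gamma^{k-1}\psi\circ\dots\circ\psi$ is the isomorphism $-[-1]_F(x)$ induced by complex conjugation. Modulo $I_i$, the law $F$ is additive below degree $2^i$, and $-[-1]_F(x)=x+v_ix^{2^i}+\cdots$. Comparing coefficients gives the following relation in $\pi_*(BP^{\sm k})$, cf.\ \cite{BHSZ}:
\begin{equation}\label{eq:v}
v_i\equiv\text{coefficient of $x^{2^i}$ in }\ \gamma^{k-1}g\circ\dots\circ\gamma g\circ g\pmod{I_i},
\qquad g(x)=\sum_{n\geq0}t_nx^{2^n}.
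\end{equation}
Let $c_i$ denote the same coefficient with $g$ replaced by the polynomial $\sum_{n\leq m}t_nx^{2^n}$. Then $c_i=0$ for $i>h=km$.

\subsection{Comparison with the new generators}
Let $T$ be the algebra \eqref{eq:norm} constructed from $S=S_m$ and these $s_j$. In the proof of Theorem~\ref{thm:Thom}, we take the classes $y_\alpha$ belonging to $U$ to be the appropriate $s_j$ themselves. The ring $D=\pi^u_*T$ is polynomial over $\Z$ on the $h$ classes $\gamma^lt_n$ with $0\leq l<k$ and $1\leq n\leq m$.

\begin{proposition}\label{prop:v}
In $D$ we have $v_i\equiv c_i$ modulo $I_i$ for all $i\geq1$.
\end{proposition}
\begin{proof}
If $k=1$, this follows from \eqref{eq:v} by induction on $i$, since $I_iD$ contains all the polynomial generators of degree less than $|v_i|$. Assume that $k\geq2$, and put
\[
J=(G\cdot r_j:j\in S_m),\qquad J_0=(G\cdot s_j:j\in S_m).
\]

\emph{Step 1: the ideal $J_0H_*A$ is closed under $Q_2$.}
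The classes $s_j$ with $j\neq2^i-1$ generate the kernel of $H_*MU\to H_*H\F$, which is closed under $Q_2$. So we may work in the $k$-fold tensor power of the image of this map. There $t_n$ becomes $\eta_n^2$, where
\[
\eta_n=\sum_{a+b=n}\xi'_a\zeta_b^{2^a}.
\]
Here the $\zeta_b$ are the conjugate Milnor generators in one tensor factor, and the $\xi'_a$ are the Milnor generators in an adjacent one. The operation $Q_1$ kills squares and satisfies $Q_1(xy)=x^2Q_1y+y^2Q_1x$. Steinberger's formula and the relation $\sum\xi_a\zeta_b^{2^a}=0$ give $Q_1\xi_a=\xi_{a+1}+\xi_1\xi_a^2$ by induction. It follows that
\[
Q_1\eta_n=\eta_{n+1}+\xi'_1\eta_n^2,\qquad Q_2t_n=t_{n+1}+(\xi'_1)^2t_n^2\qquad(n\geq1).
\]
Step 1 follows from equivariance and the Cartan formula.

\emph{Step 2: $J\subset J_0+I$.}
Let $f_0\colon A[W]\to A$ be the composite of $f$ with the augmentation $A[W']\to A$. It is $E_4$ on underlying spectra. The classes $b_\alpha$ of Proposition~\ref{prop:realize} may be chosen in $\pi^u_*A[W]$, and then $f_0(b_\alpha)\in J_0$.

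We claim that $f_0$ sends $\widetilde H_*W$ into $J_0H_*A$. The ring $H_*W$ is generated by the iterates of $Q_2$ on the classes $[b_\alpha]$. The Hurewicz image of $b_\alpha$ in $H_*A\otimes H_*W$ is $1\otimes[b_\alpha]$ plus multiples of elements of $\widetilde H_*W$ of lower degree. So the claim follows from Step 1 by induction on the degree.

For $j\in S_m$, the class $r_j$ lies in the ideal of $\pi^u_*A[W']$ generated by the values of $f$ on coordinates. Applying the augmentation, we see that its Hurewicz image lies in $J_0H_*A$. Since $H_*A$ is polynomial over $\pi^u_*A/I$, this gives $r_j\in J_0+I$.

\emph{Step 3: comparison of the ideals.}
Let $K_j$ be the ideal generated by the elements of $J_0+I$ of degree less than $2j$. We show by induction that $K_j$ is also generated by the elements of $J+I$ of degree less than $2j$. The inductive step is immediate if $j\notin S_m$. If $j\in S_m$, then Step 2 gives
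\[
r_j\equiv a\cdot s_j+c\,v_i\pmod{K_j},\qquad a\in\F[G/C_2],\quad c\in\F,
\]
where the second term is present only if $j=2^i-1$. Let $\nu=1+\gamma+\dots+\gamma^{k-1}$. By \eqref{eq:v}, $v_i=\nu t_i$ in $V_j(A)$. Since $r_j$ generates $V_j(A)$, the element $a+c\nu$ is a unit. As $\nu^2=0$, so is $a$. This completes the induction.

We also have $\nu a=\nu$ and $\nu v_i\equiv0$ modulo $I_i$. For $j=2^i-1$ with $i>m$, it follows that $\nu t_i\equiv\nu r_j$ modulo $K_j$. Moreover $K_j\subset J+I_i$ whenever $j=2^i-1$. Consequently the following elements vanish in $D/I_i$: all conjugates of the $s_n$ with $n\in S_m$ and $n<2^i-1$, and also $\nu t_i$ if $i>m$. Substituting this into \eqref{eq:v} proves the proposition.
\end{proof}

With Proposition~\ref{prop:v} in hand, the commutative algebra is the same as for the standard generators in \cite{BHSZ}. We include the argument.

\begin{proof}[Proof of Theorem~\ref{thm:BP}]
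The multiplicative structures were constructed in Section~\ref{sec:MUG}. By Proposition~\ref{prop:v}, $I_{i+1}D=(2,c_1,\dots,c_i)$. A point of $D/I_{h+1}$ with values in a field is a $k$-tuple of additive polynomials with linear term $x$ whose composite is $x$. Degrees multiply, so each polynomial is $x$. Therefore $D/I_{h+1}$ is finite. Since $D$ is graded local and regular of dimension $h+1$, the sequence $2,v_1,\dots,v_h$ is regular. This proves (i).

For (ii), consider the $G$-invariant point $p\colon D\to\F$ sending the conjugates of $t_m$ to $1$ and the other generators to $0$. At this point all $k$ polynomials equal $g_0(x)=x+x^{2^m}$. As $k$ is a power of $2$, their composite is $x+x^{2^h}$. So the formal group $\Gamma$ at $p$ has height $h$. The group $G$ acts on $\Gamma$, and the action is faithful because $\gamma^k$ acts as $[-1]$.

The derivative at $p$ of the composition map is
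\[
(\delta_0,\dots,\delta_{k-1})\longmapsto\sum_l\delta_l\circ g_0^{\circ l},
\]
where each $\delta_l$ is a combination of $x^2,\dots,x^{2^m}$. The polynomial $x^{2^n}\circ g_0^{\circ l}$ is monic of degree $2^{n+lm}$, so this derivative is invertible. Hence $D/2$ is \'etale over $\F[c_1,\dots,c_h]$ at $p$, and $D/I_h$ is \'etale over $\F[v_h]$ at $p$.

Let $E$ be the Lubin--Tate spectrum of $\Gamma$, with maximal ideal $\mathfrak m$ and $K_*=E_*/\mathfrak m=\F[u^{\pm1}]$. Let $X$ be the underlying ring spectrum of $T$ with $v_h$ inverted. By (i) it is Landweber exact, so $E_*X$ is flat over $E_*$. The point $p$ and the identity of $\Gamma$ define a map $q\colon E_*X\to K_*$ which is invariant under the diagonal action of $G$. By Lazard's theorem on isomorphisms of formal groups of finite height, $E_*X/\mathfrak m$ is ind-\'etale over $K_*\otimes_{\F[v_h]}D/I_h$. So it is ind-\'etale over $K_*$ at $q$.

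It follows that the Hochschild cohomology of $E_*X$ over $E_*$, with coefficients in each $\mathfrak m^n/\mathfrak m^{n+1}$ via $q$, vanishes in positive degrees. The Hopkins--Miller obstruction theory \cite{Re} then shows that the space of associative ring maps $X\to E$ inducing $q$ is contractible. The same holds for maps out of the underlying spectrum of $T$, since these maps invert $v_h$. This contractible space is preserved by $G$, so it has a homotopy fixed point. Such a point is a Borel equivariant ring map $T\to E$, and its adjoint is the required map $T\to F(EG_+,E)$.
\end{proof}

\end{document}
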